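\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ii}{\mathrm i}
\newcommand{\E}{\mathbb E}
\newcommand{\Dr}{\mathcal D}
\DeclareMathOperator{\sech}{sech}

\title[Beyond the Odlyzko--Serre bound]
{Beyond the Odlyzko--Serre Bound for Discriminants, Ideal Classes, and Norm Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
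We prove, without any hypothesis on zeros, that the root discriminants of number fields of growing degree have lower limit strictly greater than $4\pi e^{\gamma}$, and strictly greater than $4\pi e^{1+\gamma}$ for totally real fields. These are the unconditional constants of Odlyzko and Serre. The gain is very small, but the same constants hold for the least norm in every ideal class and for the minimum of the norm form on an arbitrary lattice. There they replace the considerably smaller constants of Zimmert and of Rogers and Mulholland.

The proof starts from the potential theory recently used to find the rates of the Cohn--Elkies and Delsarte programs. For norm forms, a Dirichlet problem in the critical strip produces exactly the Odlyzko--Serre constants, and no Poisson summation certificate does better. Attaining these constants would require a zeta function to meet its convexity bound at every height. We exclude this with a Weyl bound whose constant is only exponential in the degree.
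\end{abstract}

\maketitle
\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

The norm form on $V=\mathbb R^{r_1}\times\mathbb C^{r_2}$, a space of dimension $n=r_1+2r_2$, is the product of the absolute values of the real coordinates and the squared absolute values of the complex ones. A lattice is admissible if this form is bounded away from zero on its nonzero points. Ideals of number fields are admissible, so a bound on the density of admissible lattices bounds discriminants from below and produces an ideal of small norm in every ideal class. This is Minkowski's method. Rogers~\cite{Rogers} and Mulholland~\cite{Mulholland} sharpened it by Blichfeldt's packing argument.

In the 1970s Stark~\cite{Stark}, Odlyzko~\cite{Odlyzko76}, and Serre~\cite{Serre} obtained much stronger bounds for discriminants from the Euler product and the zeros of the Dedekind zeta function; see~\cite{Poitou,Odlyzko90}. Their unconditional constants are the asymptotic limit of the explicit formula, and we know of no later improvement valid for all fields. Zimmert~\cite{Zimmert} used only the functional equation, and obtained smaller constants that apply to every ideal class.

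The corresponding linear programs for packings and codes have now been solved asymptotically: the Cohn--Elkies program~\cite{CohnElkies} in~\cite[Chapter~1]{OpenAI}, and Delsarte's programs for binary and spherical codes by Salmon~\cite{Salmon}. Such a solution raises the question of whether the objects being bounded can attain it. We take up that question for the norm form. The barrier for linear programming turns out to be the Odlyzko--Serre bound, and we pass it.

Give $V$ the measure $2^{r_2}$ times Lebesgue measure, write $N$ for the norm form, and put
\[
 m(L)=\inf_{x\in L\setminus\{0\}}N(x),\qquad
 M(r_1,r_2)=\sup\{m(L):L\subset V\text{ a lattice of covolume }1\}.
\]
For a number field $K$, let $D_K$ be the absolute value of the discriminant. With $\gamma$ denoting Euler's constant, the Odlyzko--Serre constants are
\[
 A=4\pi e^{1+\gamma}=60.839\ldots,\qquad B=4\pi e^{\gamma}=22.381\ldots,
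\]
and their bound is $D_K\ge A^{r_1}B^{2r_2}e^{-o(n)}$.

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $\varepsilon>0$ and $n_0$ such that, for every signature with $n\ge n_0$,
\[
 M(r_1,r_2)\le\bigl(A^{r_1}B^{2r_2}e^{\varepsilon n}\bigr)^{-1/2}.
\]
Consequently, every number field $K$ of degree $n\ge n_0$ satisfies
\[
 D_K\ge A^{r_1}B^{2r_2}e^{\varepsilon n},
\]
and each of its ideal classes contains an integral ideal of norm at most
\[
 \bigl(A^{r_1}B^{2r_2}e^{\varepsilon n}\bigr)^{-1/2}\sqrt{D_K}.
\]
\end{theorem}

The gain comes from an estimate for exponential sums over admissible lattices. For Dedekind zeta functions it takes the following form. Throughout, $s=\sigma+\ii t$.

\begin{theorem}[Weyl bound in large degree]\label{thm:weyl}
For every $\Delta\ge1$ there is a constant $C_\Delta$ such that every number field $K$ of degree $n$ with $D_K\le\Delta^n$ satisfies
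\[
 |\zeta_K(s)|\le C_\Delta^{\,n}\,|t|^{n/6}\ln|t|
 \qquad(\tfrac12\le\sigma\le2,\ |t|\ge64).
\]
\end{theorem}

Whenever a zero-free half-plane $\sigma>\theta$ is available, the explicit formula gives the discriminant constants
\begin{equation}\label{eq:AB}
 \ln B_\theta=\gamma+\ln8\pi-\int_0^\infty\frac{1-\sech((\theta-\frac12)x)}{2\sinh(x/2)}\,dx,\qquad
 \ln\frac{A_\theta}{B_\theta}=\int_0^\infty\frac{\sech((\theta-\frac12)x)}{2\cosh(x/2)}\,dx.
\end{equation}
Thus $A_1=A$ and $B_1=B$, while $\theta=\frac12$ gives Serre's constants under the generalized Riemann hypothesis (GRH). Our gain can be added to such information, for example at $\theta=\frac78$.

\begin{theorem}[Zero-free half-planes]\label{thm:halfplane}
For $\frac56<\theta\le1$ there is $\varepsilon_\theta>0$ such that
\[
 D_K\ge A_\theta^{r_1}B_\theta^{2r_2}e^{\varepsilon_\theta n}
\]
for every number field $K$ of sufficiently large degree whose zeta function has no zero in $\sigma>\theta$.
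\end{theorem}

\begin{remark}[The size of the gain]
The constant $\varepsilon$ is effective but extremely small. It is exponentially small in the height at which our exponential sum estimate becomes nontrivial, and we have not computed it. For discriminants, the content of Theorem~\ref{thm:main} is therefore that the Odlyzko--Serre constants are not sharp. It falls far short of the GRH constants. We make no claim about the rates of codes.
\end{remark}

\begin{remark}[Earlier ideas]
Treating the normalized logarithm of a transform as a subharmonic function, and deducing concentration of mass from its harmonic majorant, is the method of~\cite[Chapter~1]{OpenAI} and~\cite[Section~3]{Salmon}. Proposition~\ref{prop:barrier} is their argument with a different gamma factor. Building auxiliary functions on the Mellin side and checking signs at saddle points also follows~\cite[Chapter~1]{OpenAI}. The use of kernels of prescribed sign in the functional equation of a partial zeta function is Zimmert's.

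For a fixed field, the exponent $n/6$ is due to Heath-Brown~\cite{HB88}, by van der Corput's method, which we also use. What we add to it is the dependence on the degree, and the extension to admissible lattices. Connections between convexity bounds and zeros in a strip appear in~\cite{HB09,ST}. The new step is to feed cancellation at one large fixed height back into the bound at $s=1$.
\end{remark}

\subsection*{Numerical comparisons}

Table~\ref{tab:constants} lists the constants that take the place of $A$ and $B$ in each result. A bound for lattices implies the same bound for ideal classes, which implies it for discriminants. The last row comes from infinite towers, and limits what any lower bound can give.

\begin{table}[htbp]
\centering
\footnotesize
\begin{tabular}{@{}llrr@{}}
Source & Applies to & Real & Complex\\ \hline
Minkowski & lattices & $7.38\ldots$ & $5.80\ldots$\\
Rogers, Mulholland~\cite{Rogers,Mulholland} & lattices & $32.5\ldots$ & $15.7\ldots$\\
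Zimmert~\cite{Zimmert} & ideal classes & $50.7$ & $19.9$\\
Odlyzko, Serre~\cite{Odlyzko90} & discriminants & $A=60.83\ldots$ & $B=22.38\ldots$\\ \hline
Theorem~\ref{thm:main} & lattices & $Ae^{\varepsilon}$ & $Be^{\varepsilon}$\\ \hline
Serre, under GRH~\cite{Serre} & discriminants & $215.3\ldots$ & $44.7\ldots$\\
Hajir--Maire--Ramakrishna~\cite{HMR} & examples & $857.5\ldots$ & $78.4\ldots$
\end{tabular}
\caption{Asymptotic constants per unit of degree.}
\label{tab:constants}
\end{table}

\section{Admissible lattices and their zeta functions}\label{sec:lattices}

Write $V=\prod_vV_v$, where $V_v$ is $\mathbb R$ or $\mathbb C$ and has dimension $d_v$. Then $N(x)=\prod_v|x_v|^{d_v}$. Products and quotients of vectors are taken coordinatewise. Our measure is self-dual for
\[
 \langle x,\xi\rangle=\sum_vd_v\Re(x_v\xi_v),\qquad
 \widehat f(\xi)=\int_Vf(x)e^{-2\pi\ii\langle x,\xi\rangle}\,dx,
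\]
and $L^*$ denotes the dual lattice for this pairing. The Gaussian $\mathsf e(x)=\exp(-\pi\sum_vd_v|x_v|^2)$ equals its Fourier transform, and
\begin{equation}\label{eq:G}
 G(s)=\int_V\mathsf e(x)N(x)^{s-1}\,dx
 =\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^{r_1}\bigl((2\pi)^{1-s}\Gamma(s)\bigr)^{r_2}
 \qquad(\sigma>0).
\end{equation}
In particular $G(1)=1$. The abelian group $\mathbb T=\{a\in V:N(a)=1\}$ preserves both $N$ and the measure. We normalize its Haar measure so that $dx=e^y\,da\,dy$ in the coordinates $x=e^{y/n}a$.

\begin{definition}[Admissibility]
For $0<\varrho\le1$, a lattice $L$ is \emph{$\varrho$-admissible} if it has covolume $1$ and $m(L)\ge\varrho^n$.
\end{definition}

In Sections~\ref{sec:lattices}--\ref{sec:sums}, the letter $C$ denotes constants depending at most on $\varrho$, and never on $n$ or the signature. One constant factor at each place costs $C^n$ in total.

For a vector $b$ of positive numbers, put
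\[
 \mathbb B(b)=\{x:|x_v|\le b_v\text{ for all }v\},\qquad
 \omega_b(x)=\prod_v(1+|x_v|/b_v)^{-3}.
\]
A scalar $b$ stands for the constant vector.

\begin{lemma}[Counting]\label{lem:count}
If $L$ is $\varrho$-admissible, then
\[
 \sum_{x\in L\setminus\{0\}}\omega_b(x)\le C^nN(b),\qquad
 \sum_{\xi\in L^*}\omega_b(\xi)\le C^n\bigl(1+N(b)\bigr).
\]
The same bounds hold with the indicator of $\mathbb B(b)$ in place of $\omega_b$.
\end{lemma}

\begin{proof}
Acting by $\mathbb T$, we may take $b$ to be a scalar. Distinct points of $L$ differ by at least $\varrho$ in some coordinate. Hence $\mathbb B(b)$ contains no nonzero point if $b<\varrho$, and otherwise at most $(1+2b/\varrho)^n\le(3b/\varrho)^n$ points, by comparing volumes. This proves the first bound for indicators. It passes to $\omega_b$ through the inequality
\begin{equation}\label{eq:dyadic}
 \omega_b\le8^n\sum_k\Bigl(\prod_v8^{-k_v}\Bigr)\mathbf 1_{\mathbb B(2^kb)},
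\end{equation}
where $k$ runs over vectors of nonnegative integers, because $d_v\le2$. By Poisson summation and $\mathsf e(bx)\le C^n\omega_{1/b}(x)$,
\[
 \#(L^*\cap\mathbb B(b))\le e^{\pi n}\sum_{\xi\in L^*}\mathsf e(\xi/b)
 =e^{\pi n}N(b)\sum_{x\in L}\mathsf e(bx)\le C^n\bigl(N(b)+1\bigr).
\]
A second use of \eqref{eq:dyadic} finishes the proof.
\end{proof}

Suppose that $\varrho$-admissible lattices exist. By Mahler's criterion they form a compact set, on which $\mathbb T$ acts. By the Markov--Kakutani theorem this set carries an invariant probability measure. Fix one, and write $\E$ for its expectation.

The dual lattices also form a compact invariant set. Their minima $m(L^*)$ are therefore bounded away from zero, since otherwise $\mathbb T$ would move nonzero dual vectors arbitrarily close to the origin. This last bound may depend on $n$ in any way, and we use it only for convergence.

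\begin{definition}[Zeta function]\label{def:zeta}
The measure $\E\sum_{x\in L\setminus\{0\}}\delta_x$ is $\mathbb T$-invariant, so there is a positive Radon measure $\nu$ on $[n\ln\varrho,\infty)$ with
\[
 \E\sum_{x\in L\setminus\{0\}}f(x)=\int\!\!\int_{\mathbb T}f(e^{y/n}a)\,e^y\,da\,d\nu(y).
\]
Put
\[
 Z(s)=\int e^{(1-s)y}\,d\nu(y),\qquad\Lambda(s)=G(s)Z(s).
\]
Define $\nu^*$, $Z^*$, and $\Lambda^*$ in the same way from the dual lattices.
\end{definition}

\begin{proposition}[Functional equation]\label{prop:fe}
The integrals $Z$ and $Z^*$ converge absolutely for $\sigma>1$. The function $\Lambda(s)-\frac1{s-1}+\frac1s$ extends to an entire function that is bounded in vertical strips, and $\Lambda(s)=\Lambda^*(1-s)$.
\end{proposition}

\begin{proof}
This is Hecke's argument. Put $\vartheta(w)=\E\sum_{x\ne0}\mathsf e(e^{w/n}x)$, and define $\vartheta^*$ from the duals. Both decay faster than any exponential as $w\to+\infty$, and Poisson summation gives
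\[
 1+\vartheta(w)=e^{-w}\bigl(1+\vartheta^*(-w)\bigr).
\]
Thus $\int_{\mathbb R}\vartheta(w)e^{sw}\,dw$ converges for $\sigma>1$. By Fubini--Tonelli and \eqref{eq:G}, it equals $G(s)Z(s)$. Splitting the integral at $w=0$ gives
\[
 \Lambda(s)=\frac1{s-1}-\frac1s+\int_0^\infty\vartheta(w)e^{sw}\,dw
 +\int_0^\infty\vartheta^*(w)e^{(1-s)w}\,dw,
\]
and the same formula holds with the roles of the lattices and their duals exchanged.
\end{proof}

\begin{example}[Ideal classes]\label{ex:ideals}
Let $\mathcal C$ be an ideal class of $K$, and let $\mathfrak b\in\mathcal C^{-1}$. The image of $\mathfrak b$ in $V$ has covolume $\sqrt{D_K}\,N\mathfrak b$. Let $L$ be its rescaling to covolume $1$. The integral ideals in $\mathcal C$ are the ideals $x\mathfrak b^{-1}$ with $0\ne x\in\mathfrak b$, so
\begin{equation}\label{eq:ideal-min}
 m(L)=D_K^{-1/2}\min\{N\mathfrak a:\mathfrak a\in\mathcal C\text{ integral}\}\ge D_K^{-1/2}.
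\end{equation}
The dual $L^*$ is again a rescaled ideal. If $D_K\le\Delta^n$, both lattices are therefore $\Delta^{-1/2}$-admissible.

By Dirichlet's unit theorem, the orbit $\mathbb TL$ is compact. Take $\E$ to be its invariant measure. Unfolding over the units shows that $Z(s)$ is a constant multiple of $D_K^{s/2}\zeta(s,\mathcal C)$, where $\zeta(s,\mathcal C)$ is the partial zeta function. Since $Z$ has residue $1$ at $s=1$,
\begin{equation}\label{eq:partial}
 \zeta(s,\mathcal C)=\rho_{\mathcal C}\,D_K^{(1-s)/2}Z(s),\qquad
 \rho_{\mathcal C}=\operatorname*{Res}_{s=1}\zeta(s,\mathcal C)>0.
\end{equation}
\end{example}

\section{From a Dirichlet problem to the Odlyzko--Serre constants}\label{sec:dirichlet}

For a holomorphic function $f$ that is real on the real axis, write
\[
 \Dr f(\sigma,t)=f(\sigma)-\Re f(\sigma+\ii t).
\]
This measures the decay of $e^{nf}$ along a vertical line.

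\subsection{The solution in a strip}

Put $g=\frac1n\log G$ on $\sigma>0$, and
\[
 \mu(x)=\frac{r_1}n\cdot\frac1{1-e^{-2x}}+\frac{r_2}n\cdot\frac1{1-e^{-x}}.
\]
The series $(\log\Gamma)''(s)=\sum_{k\ge0}(s+k)^{-2}$ gives
\begin{equation}\label{eq:g}
 g''(s)=\int_0^\infty x\mu(x)e^{-sx}\,dx,\qquad
 \Dr g(\sigma,t)=\int_0^\infty\frac{1-\cos tx}{x}\,\mu(x)e^{-\sigma x}\,dx.
\end{equation}
We will use the elementary facts
\begin{equation}\label{eq:mu}
 \frac1{2x}\le\mu(x)\le1+\frac1{2x},\qquad
 (1-e^{-2x})\mu(x)\ge\frac12,
\end{equation}
and
\begin{equation}\label{eq:frullani}
 \int_0^\infty\frac{1-\cos tx}{x}e^{-ax}\,dx=\frac12\ln\Bigl(1+\frac{t^2}{a^2}\Bigr)\qquad(a>0).
\end{equation}

\begin{definition}[Strip potential]
For $\frac12<\theta\le\frac32$, define
\[
 h_\theta(s)=g(\theta)+\int_0^\infty\frac{\mu(x)e^{-\theta x}}x
 \left(\frac{\cosh((s-\frac12)x)}{\cosh((\theta-\frac12)x)}-1\right)dx
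 \qquad(1-2\theta<\sigma<2\theta).
\]
Put $\varphi_\theta=g-h_\theta$ on $0<\sigma<2\theta$, and $u_*=\varphi_1'(1)$.
\end{definition}

The function $h_\theta$ is holomorphic and satisfies $h_\theta(1-s)=h_\theta(s)$. Also $h_1(0)=h_1(1)=0$. The next lemma shows that $\Re h_\theta$ solves the symmetric Dirichlet problem on $1-\theta\le\sigma\le\theta$ with boundary values $\Re g(\theta+\ii t)$.

\begin{lemma}[Properties of the potential]\label{lem:potential}
The following hold uniformly in the signature.
\begin{enumerate}
\item[(a)] $\Re\varphi_\theta=0$ on $\sigma=\theta$, and
$n\varphi_\theta'(\theta)=-\frac12\ln(A_\theta^{r_1}B_\theta^{2r_2})$. In particular,
\[
 e^{nu_*}=(A^{r_1}B^{2r_2})^{-1/2},\qquad-2.1<u_*<-1.5.
\]
\item[(b)] For $\frac12\le\sigma\le\theta$, we have
$\Dr\varphi_\theta\ge\frac{\theta-\sigma}4\ln(1+t^2/\theta^2)$.
\item[(c)] For $0<\sigma\le1$, we have $\Dr\varphi_1\ge\frac{1-\sigma}8\ln(1+t^2/\sigma^2)$. For $1\le\sigma\le\frac32$, we have $\Dr\varphi_1\ge-C(\sigma-1)t^2$.
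\item[(d)] For $0<\sigma\le\frac32$ and $j=2,3$, we have $|\varphi_1^{(j)}(s)|\le C\sigma^{-j}$. Both $\Re g$ and $\Re h_\theta$ are $O(1+|t|)$ on closed vertical strips inside their domains.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtracting $\Dr h_\theta$ from \eqref{eq:g} gives
\begin{equation}\label{eq:decay}
 \Dr\varphi_\theta(\sigma,t)=\int_0^\infty\frac{1-\cos tx}x\,
 \mu(x)e^{-x/2}\frac{\sinh((\theta-\sigma)x)}{\cosh((\theta-\frac12)x)}\,dx.
\end{equation}
This vanishes at $\sigma=\theta$, as does $\varphi_\theta(\theta)$. With $a=\theta-\frac12$, we have
\[
 h_\theta'(\theta)=\int_0^\infty\mu(x)e^{-\theta x}\tanh(ax)\,dx,\qquad
 g'(\theta)=g'(\tfrac12)+\int_0^\infty\mu(x)e^{-x/2}(1-e^{-ax})\,dx.
\]
Since $e^{-ax}(1+\tanh ax)=\sech ax$,
\[
 \varphi_\theta'(\theta)=g'(\tfrac12)+\int_0^\infty\mu(x)e^{-x/2}(1-\sech ax)\,dx.
\]
The values of $\Gamma'/\Gamma$ at $\frac14$ and $\frac12$ give $-2ng'(\frac12)=n(\gamma+\ln8\pi)+\frac\pi2r_1$. Moreover,
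\[
 2n\mu(x)e^{-x/2}=\frac n{2\sinh(x/2)}+\frac{r_1}{2\cosh(x/2)},\qquad
 \int_0^\infty\frac{dx}{2\cosh(x/2)}=\frac\pi2.
\]
Comparison with \eqref{eq:AB} proves (a). At $\theta=1$ the two integrals in \eqref{eq:AB} equal $\ln2$ and $1$.

For $\sigma\le\theta$, the factor multiplying $(1-\cos tx)/x$ in \eqref{eq:decay} is at least
$\mu(x)e^{-\theta x}\sinh((\theta-\sigma)x)$. By \eqref{eq:mu}, this is at least $\frac{\theta-\sigma}2e^{-\theta x}$, and \eqref{eq:frullani} gives (b). When $\theta=1$, concavity gives $1-e^{-2(1-\sigma)x}\ge(1-\sigma)(1-e^{-2x})$, so the same factor is at least $\frac{1-\sigma}4e^{-\sigma x}$. This gives the first part of (c).

For $\theta=1$ and $1\le\sigma\le\frac32$, the factor has modulus at most $C(\sigma-1)(1+x)e^{-x/2}$. The second part of (c) follows from $1-\cos tx\le t^2x^2/2$. Finally, (d) follows from \eqref{eq:mu} by differentiating under the integrals and using $1-\cos tx\le\min\{2,t^2x^2/2\}$.
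\end{proof}

\subsection{The linear programming barrier}

Suppose that a real even Schwartz function $f$ satisfies
\begin{equation}\label{eq:LP}
 \widehat f\ge0,\qquad\widehat f(0)>f(0),\qquad
 f(x)\le0\quad\text{when }N(x)\ge e^{nu}.
\end{equation}
Poisson summation then gives $M(r_1,r_2)\le e^{nu}$. This is the Cohn--Elkies program for the norm form. The following proposition is not needed for our theorems. It shows that no such function can prove Theorem~\ref{thm:main}.

\begin{proposition}[Barrier]\label{prop:barrier}
Fix $c>0$. For large $n$, no function satisfies \eqref{eq:LP} with $u=u_*-c$.
\end{proposition}

\begin{proof}
Suppose that $f$ does, and put $f_0=\widehat f-f$, so that $\widehat{f_0}=-f_0$. Let $p(y)\,dy$ be the image of $f_0(x)\,dx$ under $y=\ln N(x)$. Then $\int p<0$, while $p\ge0$ on $[nu,\infty)$. Hence
\begin{equation}\label{eq:half-mass}
 \int_{-\infty}^{nu}|p|\ge\tfrac12\|p\|_1>0.
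\end{equation}
Put $\widetilde p(s)=\int p(y)e^{(s-1)y}\,dy$. Tate's local functional equation says that
\[
 \frac1{G(s)}\int_Vf_0N^{s-1}=\frac1{G(1-s)}\int_V\widehat{f_0}N^{-s}\qquad(0<\sigma<1).
\]
Thus $\widetilde p\,e^{-n\varphi_1}$ changes sign under $s\mapsto1-s$. It has modulus at most $\|p\|_1$ on $\sigma=1$, and at most exponential growth in $t$. By Phragm\'en--Lindel\"of,
$|\widetilde p(s)|\le\|p\|_1e^{n\Re\varphi_1(s)}$ for $0<\sigma\le1$.

Fix $0<\delta<\frac12$ so small that $\varphi_1(1-\delta)+\delta u\le-c\delta/2$. For $n\ge4/\delta$, Fourier inversion on $\sigma=1-\delta$ and Lemma~\ref{lem:potential}(b) give
$|p(y)|\le\|p\|_1e^{n\varphi_1(1-\delta)+\delta y}$ almost everywhere. The left side of \eqref{eq:half-mass} is then at most $\delta^{-1}e^{-nc\delta/2}\|p\|_1$, a contradiction for large $n$.
\end{proof}

\section{Exponential sums in large degree}\label{sec:sums}

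So far the group structure of a lattice has entered only through Poisson summation. We now also translate by lattice vectors. Losses of size $C^n$ are harmless, because the height $t$ will be a large constant chosen after $C$.

\subsection{Weyl differencing}

Fix a smooth function $\beta_v\ge0$ of $|x|$ on each of $\mathbb R$ and $\mathbb C$, supported in $1\le|x|\le2$, with $\int\beta_v(x)|x|^{-d_v}\,dx=1$. Put
\[
 \psi_{s,v}(x)=\beta_v(x)|x|^{-d_vs},\qquad\psi_s(x)=\prod_v\psi_{s,v}(x_v).
\]
In this subsection, $0\le\sigma\le2$ and $t\ge64$.

\begin{lemma}[One place]\label{lem:local}
Let either $f=\psi_{s,v}$ and $\lambda=t$, or
\[
 f(x)=\psi_{s,v}(x+z)\overline{\psi_{s,v}(x)},\qquad\lambda=\max\{1,t|z|\},
\]
where $z\in V_v$ and $|z|\le\frac14$. Then
\[
 |\widehat f(\xi)|\le C\lambda^{-d_v/2}(1+|\xi|/\lambda)^{-3}.
\]
\end{lemma}

\begin{proof}
In the second case with $t|z|\le1$, each derivative of $f$ is uniformly bounded, and the claim follows. Otherwise $f=ae^{\ii\lambda p}$, where
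\[
 p(x)=-d_v\ln|x|\qquad\text{or}\qquad p(x)=-\frac{d_v}{|z|}\ln\Bigl|1+\frac zx\Bigr|.
\]
Each derivative of $a$ and $p$ is uniformly bounded on $\frac34\le|x|\le3$. Locally, $p$ is the real part of a holomorphic function whose second derivative has modulus
\[
 \frac{d_v}{|x|^2}\qquad\text{or}\qquad\frac{d_v|2x+z|}{|x|^2|x+z|^2}.
\]
The eigenvalues of the Hessian of $p$ have this same modulus, so they are bounded away from zero.

After a partition of unity with boundedly many terms, we may assume that $|\nabla p(x+y)-\nabla p(x)|\ge|y|/C$ whenever $x$ and $x+y$ lie in the support of $a$. Three integrations by parts in $x$ give
\[
 |\widehat f(\xi)|^2\le\int\Bigl|\int f(x+y)\overline{f(x)}\,dx\Bigr|\,dy
 \le C\int(1+\lambda|y|)^{-3}\,dy\le C\lambda^{-d_v}.
\]
If $|\xi|$ exceeds a suitable constant times $\lambda$, the phase of the Fourier integral has gradient at least $|\xi|$. Three integrations by parts then give $|\widehat f(\xi)|\le C|\xi|^{-3}$. The two bounds together prove the lemma.
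\end{proof}

\begin{proposition}[Exponential sums]\label{prop:sums}
Let $L$ be $\varrho$-admissible, let $X>0$, and put $\Sigma=\sum_{x\in L}\psi_s(x/X)$. Then $\Sigma=0$ for $X<\varrho/2$, and
\begin{align}
 |\Sigma|&\le\bigl(CX^{1/2}t^{1/6}\bigr)^n&&\text{for }X\le t^{2/3},\label{eq:weyl-sum}\\
 |\Sigma|&\le C^n\bigl(t^{n/2}+X^nt^{-n/2}\bigr)&&\text{for all }X.\label{eq:poisson-sum}
\end{align}
If $L^*$ is also $\varrho$-admissible, then
\begin{equation}\label{eq:dual-sum}
 |\Sigma-X^n\widehat{\psi_s}(0)|\le(Ct^{1/2})^n.
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be a product over the places of functions as in Lemma~\ref{lem:local}, with parameters $\lambda=(\lambda_v)$. Poisson summation and Lemma~\ref{lem:count} give
\begin{equation}\label{eq:B-process}
 \Bigl|\sum_{x\in L}f(x/X)\Bigr|
 \le\frac{C^nX^n}{N(\lambda)^{1/2}}\sum_{\xi\in L^*}\omega_{\lambda/X}(\xi)
 \le C^n\Bigl(N(\lambda)^{1/2}+\frac{X^n}{N(\lambda)^{1/2}}\Bigr).
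\end{equation}
Taking $f=\psi_s$ proves \eqref{eq:poisson-sum}. Removing the term $\xi=0$ and applying the first bound of Lemma~\ref{lem:count} to $L^*$ proves \eqref{eq:dual-sum}.

The sum $\Sigma$ runs over nonzero points of $\mathbb B(2X)$. It is empty for $X<\varrho/2$ and has modulus at most $(CX)^n$, which proves \eqref{eq:weyl-sum} for $X\le t^{1/3}$.

Now let $t^{1/3}\le X\le t^{2/3}$, and put $H=Xt^{-1/3}$, so that $1\le H\le X/4$. The set $\mathbb B(H/2)$ has measure at least $H^n$, so some translate of it contains at least $H^n$ points of $L$. Subtracting one of these points gives a set $\mathcal H\subset L$ with $0\in\mathcal H$, $|\mathcal H|\ge H^n$, and $\mathcal H-\mathcal H\subset\mathbb B(H)$. Then
\[
 |\mathcal H|\,\Sigma=\sum_{x\in L\cap\mathbb B(3X)}\ \sum_{h\in\mathcal H}\psi_s\Bigl(\frac{x+h}X\Bigr).
\]
By Cauchy--Schwarz and Lemma~\ref{lem:count},
\begin{equation}\label{eq:A-process}
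 |\Sigma|^2\le\Bigl(\frac{CX}H\Bigr)^n\sum_{h\in L\cap\mathbb B(H)}
 \Bigl|\sum_{x\in L}\psi_s\Bigl(\frac{x+h}X\Bigr)\overline{\psi_s\Bigl(\frac xX\Bigr)}\Bigr|.
\end{equation}
Apply \eqref{eq:B-process} to the inner sum, with $\lambda_v=\max\{1,t|h_v|/X\}\le t^{2/3}$. There are at most $(CH)^n$ values of $h$, so
\[
 \sum_hN(\lambda)^{1/2}\le(CHt^{1/3})^n=(CX)^n.
\]
For the other term, group the $h$ according to the least integers $k_v\ge0$ with $\lambda_v\le2^{k_v}$. These satisfy $2^{k_v}\le2t^{2/3}$, and each group lies in $\mathbb B(2^kX/t)$. The resulting sums over $k$ are products of geometric series, and
\[
 \sum_hN(\lambda)^{-1/2}
 \le C^n\sum_k\frac{1+N(2^k)(X/t)^n}{N(2^k)^{1/2}}
 \le C^n\bigl(1+(Xt^{-2/3})^n\bigr)\le C^n.
\]
Thus \eqref{eq:A-process} gives $|\Sigma|^2\le(CX^2/H)^n=(CXt^{1/3})^n$.
\end{proof}

\subsection{Consequences for zeta functions}

Put $k(y)=\int_{\mathbb T}\psi_0(e^{y/n}a)\,da$. This is a probability density supported in $[0,n\ln2]$. With $X=e^{w/n}$, Definition~\ref{def:zeta} gives
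\begin{equation}\label{eq:S}
 S(w,s):=\int k(y-w)e^{(1-s)y}\,d\nu(y)=e^{-sw}\,\E\sum_{x\in L}\psi_s(x/X).
\end{equation}
Consequently $Z(s)=\int_{\mathbb R}S(w,s)\,dw$ for $\sigma>1$.

\begin{corollary}[Cancellation in the tail]\label{cor:tail}
For $T\ge64$, put $W=\frac25n\ln T$ and $\chi(y)=\int_W^\infty k(y-w)\,dw$. Then $0\le\chi\le1$, and $\chi(y)=1$ for $y\ge W+n$. For $1<\sigma\le2$ and $T\le|t|\le2T$,
\[
 \Bigl|\int\chi(y)e^{(1-s)y}\,d\nu(y)\Bigr|\le\frac{(CT^{-1/30})^n}{\sigma-1}.
\]
\end{corollary}

\begin{proof}
By conjugation we may take $t>0$. The integral equals $\int_W^\infty S(w,s)\,dw$. For $T^{2/5}\le X\le t^{2/3}$, the bound \eqref{eq:weyl-sum} gives $|\Sigma|\le(CT^{-1/30}X)^n$. For larger $X$, the bound \eqref{eq:poisson-sum} gives $|\Sigma|\le(CT^{-1/6}X)^n$. Hence $|S(w,s)|\le(CT^{-1/30})^ne^{(1-\sigma)w}$ for $w\ge W$, and we integrate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
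Use the lattices of Example~\ref{ex:ideals}, with $\varrho=\Delta^{-1/2}$. For $\sigma>1$,
\[
 Z(s)=\int_{n\ln(\varrho/2)}^0S(w,s)\,dw+\frac{\widehat{\psi_s}(0)}{s-1}
 +\int_0^\infty\bigl(S(w,s)-e^{(1-s)w}\widehat{\psi_s}(0)\bigr)\,dw.
\]
By \eqref{eq:dual-sum}, the last integrand has modulus at most $e^{-\sigma w}(Ct^{1/2})^n$. The formula therefore continues to $0<\sigma<2$, $t>64$.

Let $\sigma\ge\frac12$. The range $w\ge\frac23n\ln t$ contributes at most $(Ct^{1/6})^n$. The remaining range has length at most $Cn\ln t$. On it, the integrands have modulus at most $(Ct^{1/6})^n$, by \eqref{eq:weyl-sum} and $|\widehat{\psi_s}(0)|\le(Ct^{-1/2})^n$. Thus $|Z(s)|\le C^nt^{n/6}\ln t$, and by continuity this also holds for $\sigma=2$ or $t=64$.

The function
\[
 \Xi_K(s)=s(s-1)D_K^{s/2}G(s)\zeta_K(s)
\]
is entire of finite order and invariant under $s\mapsto1-s$. On $\sigma=2$, the Euler product gives $|\zeta_K(s)|\le\zeta(2)^n$. Phragm\'en--Lindel\"of, applied to $\Xi_K(s)/(s+2)^2$, therefore gives
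\begin{equation}\label{eq:Xi}
 |\Xi_K(s)|\le C^n(1+|t|)^2\qquad(-1\le\sigma\le2).
\end{equation}
At $s=1$ this says $\sqrt{D_K}\sum_{\mathcal C}\rho_{\mathcal C}\le C^n$. Summing \eqref{eq:partial} over the ideal classes proves the theorem.
\end{proof}

\section{Asymptotic b&#8203;ounds}\label{sec:bounds}

We will integrate the functional equation against a multiplier close to $e^{-nh_1(s)}$. This produces a primal kernel, to be paired with $\nu$, and a dual kernel, to be paired with $\nu^*$. A linear programming argument would require the first to be nonpositive and the second nonnegative. We allow the primal kernel an additional oscillating part, with frequencies between $T$ and $2T$, and control that part by Corollary~\ref{cor:tail}.

\subsection{A perturbation of the potential}

Take $\varrho=e^{-3}$. Fix an absolute constant $T\ge64$, and put $U=\frac25\ln T+1$. We require two things of $T$. First, $CT^{-1/30}\le e^{-2}$ in Corollary~\ref{cor:tail}. Second,
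\begin{equation}\label{eq:T}
 \Re\varphi_1(s)+(1-\sigma)U\le-4(1-\sigma)\qquad(\tfrac12\le\sigma\le1,\ |t|\ge T).
\end{equation}
This holds for large $T$: by Lemma~\ref{lem:potential}, the left side is at most $(1-\sigma)(C-\frac12\ln T+U)$.

\begin{lemma}[The perturbation]\label{lem:q}
There are constants $0<\alpha<1$, $0<\delta_0<\frac12$, and $Q\ge1$, and a function $q$ holomorphic near the strip $|\sigma|\le1+\delta_0$ and real on the real axis, such that
\[
 q(0)=0<q(1),\qquad q'(1)<0.
\]
On this strip, $\Re q(s)\le Q-2\alpha t^2$, the quantities $|q'(\sigma)|$, $|q''(s)|$, and $|q'''(s)|$ are at most $Q$, and
\begin{align}
 \Dr q(\sigma,t)&\ge\alpha t^2-Q|\sigma|\min\{1,t^2\}&&\text{for all }t,\label{eq:q0}\\
 \Dr q(\sigma,t)&\ge\alpha t^2-Q|\sigma-1|\min\{1,t^2\}&&\text{for }|t|\notin(T,2T).\label{eq:q1}
\end{align}
\end{lemma}

\begin{proof}
Put $a=\cosh(3\pi T/2)$, $\alpha=1/(2a)$, and
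\[
 \Phi(s)=\frac{\sin\pi s}{a+\cos\pi s},\qquad
 q_0(s)=\Phi(\kappa s),\qquad q(s)=q_0(s)+2\alpha s^2,
\]
where $0.95<\kappa<1$. The poles of $\Phi$ lie at the odd integers plus or minus $3\ii T/2$. Away from them, $\Phi$ is purely imaginary on $\sigma=0$ and on $\sigma=1$. As $\kappa\uparrow1$,
\[
 q(1)\to2\alpha>0,\qquad q'(1)\to-\frac\pi{a-1}+\frac2a<0.
\]

For any $f$, we have $\partial_\sigma\Dr f=\Dr(f')$. This is $O(\min\{1,t^2\})$ on a region where $f'$ is bounded, provided $f'''$ is bounded for $|t|\le1$. Apply this to $\Phi$ on $|t|\notin(1.1T,1.9T)$. Since $\Dr\Phi(1,t)=0$, we obtain
\[
 |\Dr q_0(1,t)|=|\Dr\Phi(\kappa,\kappa t)|=O\bigl((1-\kappa)t^2\bigr)
 \qquad(|t|\notin(T,2T)).
\]
Fix $\kappa$ so close to $1$ that this is at most $\alpha t^2$, and that $q(1)>0>q'(1)$.

Choose $\delta_0$ with $1+\delta_0<1/\kappa$. Then $q_0$ and its first three derivatives are bounded on $|\sigma|\le1+\delta_0$. Since $\Dr q=2\alpha t^2+\Dr q_0$ and $\Dr q_0(0,t)=0$, the same bound on $\partial_\sigma\Dr q_0$ gives \eqref{eq:q0} and \eqref{eq:q1} for large $Q$.
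\end{proof}

Put
\[
 \eta=\frac1{32Q},\qquad\varepsilon_0=-\frac13\eta q'(1),\qquad
 \varphi(s)=\varphi_1(s)+\eta q(s),\qquad
 \varphi^*(s)=\varphi_1(s)+\eta q(1-s).
\]
Then $0<\varepsilon_0\le\frac1{96}$ and $\varphi'(1)=u_*-3\varepsilon_0$. Finally, let $0<\delta<\delta_0/2$ be small in terms of all the preceding constants, and put $\sigma_1=1+\delta$ and $\sigma_2=1+2\delta$. None of these constants depends on $n$ or the signature. Implied constants in the rest of this subsection and the next may depend on them.

\begin{definition}[Kernels]
Put
\[
 R(s)=\frac{1+\delta/2-s}{(\sigma_1-s)(s+\delta)}.
\]
Integrating upward along any vertical line with $0<\sigma<\sigma_1$, define the real functions
\[
 F(y)=\frac1{2\pi\ii}\int R(s)e^{n\varphi(s)+(1-s)y}\,ds,\qquad
 F^*(y)=\frac1{2\pi\ii}\int R(1-s)e^{n\varphi^*(s)+(1-s)y}\,ds.
\]
\end{definition}

By Lemmas~\ref{lem:potential}(d) and~\ref{lem:q}, the integrands have Gaussian decay in $t$. This justifies all the contour shifts below.

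\begin{lemma}[Summation formula]\label{lem:summation}
For $\nu$ and $\nu^*$ as in Definition~\ref{def:zeta},
\[
 \int F\,d\nu=R(1)e^{n\eta q(1)}-R(0)+\int F^*\,d\nu^*.
\]
\end{lemma}

\begin{proof}
Put $P=Re^{n(\eta q-h_1)}$. By Fubini, the left side is $(2\pi\ii)^{-1}\int\Lambda P\,ds$ on $\sigma=1+\delta/2$. Move this line to $\sigma=-\delta/2$. The poles of $\Lambda$ contribute $P(1)-P(0)$. Substituting $1-s$ for $s$ turns the remaining integral into $\int F^*\,d\nu^*$, by Proposition~\ref{prop:fe} and the symmetry of $h_1$.
\end{proof}

\subsection{Signs of the kernels}

\begin{lemma}[The dual kernel]\label{lem:dual}
For large $n$, we have $F^*(y)\ge0$ for every real $y$.
\end{lemma}

\begin{proof}
\emph{Decay on vertical lines.} By \eqref{eq:q0},
\[
 \Dr\varphi^*\ge\Dr\varphi_1+\eta\alpha t^2-\tfrac1{32}|1-\sigma|\min\{1,t^2\}.
\]
For $\sigma\le1$, Lemma~\ref{lem:potential}(c) and $\min\{1,t^2\}\le2\ln(1+t^2)$ bound this below by
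$\frac{1-\sigma}{16}\ln(1+t^2/\sigma^2)+\eta\alpha t^2$. For $1\le\sigma\le\sigma_2$, it is at least $\eta\alpha t^2/2$ when $\delta$ is small. Hence, for some $c>0$,
\begin{equation}\label{eq:dual-decay}
 \Dr\varphi^*(\sigma,t)\ge c\ln(1+t^2/\sigma^2)\qquad(0<\sigma\le\sigma_2).
\end{equation}
Letting $t\to0$ gives $(\varphi^*)''(\sigma)\ge2c/\sigma^2$. Thus $(\varphi^*)'$ maps $(0,\sigma_2]$ increasingly onto $(-\infty,u_2]$, where $u_2=(\varphi^*)'(\sigma_2)$.

\emph{The range $y\le nu_2$.} Write $R(1-s)=a(s)/(\sigma_1-s)$, with $a(s)=(s+\delta/2)/(s+\delta)$. On $\sigma>0$ we have $|a(s)|\le1$, $a(\sigma)\ge\frac12$, and $a'(s)=O(1)$. Put $J(y)=e^{\delta y}F^*(y)$. Then $J(y)\to0$ as $y\to-\infty$, and
\[
 J'(nu)=\frac1{2\pi}\int_{\mathbb R}a(s)e^{n(\varphi^*(s)+(\sigma_1-s)u)}\,dt
\]
on every line $0<\sigma\le\sigma_2$, since the pole has been cancelled.

For $u\le u_2$, use the line on which $(\varphi^*)'(\sigma)=u$, and substitute $t=\sigma\tau/\sqrt n$. Remove the positive value of the exponential at $t=0$. By Lemma~\ref{lem:potential}(d), the integrand becomes
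\[
 a(\sigma)e^{-b\tau^2/2}+O(n^{-1/2}),\qquad2c\le b=\sigma^2(\varphi^*)''(\sigma)=O(1),
\]
uniformly in $\sigma$ for bounded $\tau$. By \eqref{eq:dual-decay}, its modulus is at most $(1+\tau^2/n)^{-cn}\le(1+c\tau^2)^{-1}$ once $cn\ge1$. Therefore $J'>0$ on all of $(-\infty,nu_2]$ for large $n$, and so $J>0$ there.

\emph{The range $y\ge nu_2$.} Moving the line past the pole to $\sigma_2$ gives
\[
 J(y)=a(\sigma_1)e^{n\varphi^*(\sigma_1)}+O\bigl(e^{n(\varphi^*(\sigma_2)-\delta u_2)}\bigr).
\]
The lower bound on $(\varphi^*)''$ gives $\varphi^*(\sigma_2)-\delta u_2\le\varphi^*(\sigma_1)-c\delta^2/4$. The first term therefore dominates.
\end{proof}

Let $I$ be the part of the integral on $\sigma=\sigma_2$ that comes from the exceptional frequencies:
\[
 I(y)=\frac1{2\pi}\int_{T<|t|<2T}R(s)e^{n\varphi(s)+(1-s)y}\,dt,\qquad s=\sigma_2+\ii t.
\]
It is real by conjugation symmetry.

\begin{lemma}[The primal kernel]\label{lem:primal}
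For large $n$ and all $y\ge n(u_*-\varepsilon_0)$, we have $F(y)\le\chi(y)I(y)$, where $\chi$ is the cutoff of Corollary~\ref{cor:tail}.
\end{lemma}

\begin{proof}
Write $y=nu$ and $\Psi(s)=\varphi(s)+(1-s)u$. Moving the line to $\sigma_2$ gives
\[
 F(y)=-F_0+I_0+I(y),\qquad
 F_0=\frac{\delta}{2(1+2\delta)}e^{n\Psi(\sigma_1)}>0,
\]
where $I_0$ is the integral over $|t|\notin(T,2T)$.

For small $\delta$ we have $\varphi'\le u_*-2\varepsilon_0$ on $[1,\sigma_2]$, and hence $\Psi(\sigma_2)\le\Psi(\sigma_1)-\varepsilon_0\delta$. Also $\Dr\varphi(\sigma_2,t)\ge\eta\alpha t^2/2$ for $|t|\notin(T,2T)$, by \eqref{eq:q1} and Lemma~\ref{lem:potential}(c). Thus $|I_0|\le F_0/2$ for large $n$.

Since $\chi(y)=1$ for $u\ge U$, it remains to show that $|I(y)|\le F_0/2$ for $-3\le u\le U$. Replace the segment from $\sigma_2+\ii T$ to $\sigma_2+2\ii T$ by the other three sides of the rectangle extending left to $\sigma=\frac12$. Do the same with the conjugate segment. We claim that on the new contour
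\begin{equation}\label{eq:detour}
 \Re\Psi(s)\le\Psi(\sigma_1)-\eta\alpha/2.
\end{equation}

On the left side, \eqref{eq:T} gives $\Re\Psi\le-2+\eta Q\le\varphi(1)-\eta\alpha$, since $\varphi(1)=\eta q(1)>0$. On the horizontal sides with $\sigma\le1$, the inequality \eqref{eq:q1} gives
\[
 \eta\Re q(s)\le\eta q(1)+2\eta Q(1-\sigma)-\eta\alpha,
\]
and \eqref{eq:T} again gives $\Re\Psi\le\varphi(1)-\eta\alpha$. Finally, $\Psi'$ is bounded on $1\le\sigma\le1+\delta_0$, $|t|\le2T$, independently of $\delta$ and of $u\in[-3,U]$. Moving from $\sigma=1$ to any $\sigma\le\sigma_2$ therefore changes $\Psi$ by at most $\eta\alpha/4$ when $\delta$ is small. As $\Psi(1)=\varphi(1)$, this proves \eqref{eq:detour}.

The contour has fixed length and $R$ is bounded on it, so $|I(y)|\le F_0/2$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that some lattice of covolume $1$ has $m(L)\ge e^{n(u_*-\varepsilon_0)}$. Form $\nu$ and $\nu^*$ from an invariant measure on the set of all such lattices. These lattices are $e^{-3}$-admissible, and $\nu$ is supported on $y\ge n(u_*-\varepsilon_0)$.

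On $\sigma=1$ we have $\Re\varphi=\eta\Re q\le\frac1{32}$. Thus $\Re\varphi(\sigma_2+\ii t)\le1$ for $|t|\le2T$ when $\delta$ is small. Lemma~\ref{lem:primal}, Fubini's theorem, and Corollary~\ref{cor:tail} give
\[
 \int F\,d\nu\le\int\chi I\,d\nu=O(e^n\cdot e^{-2n}).
\]
On the other hand, Lemmas~\ref{lem:summation} and~\ref{lem:dual} give
\[
 \int F\,d\nu\ge R(1)e^{n\eta q(1)}-R(0).
\]
Since $R(1)>0$ and $q(1)>0$, these bounds are incompatible for large $n$. Hence $M(r_1,r_2)\le e^{n(u_*-\varepsilon_0)}$. By Lemma~\ref{lem:potential}(a), this is the first assertion with $\varepsilon=2\varepsilon_0$. The other two follow from \eqref{eq:ideal-min}.
\end{proof}

\subsection{Zero-free half-planes}

For discriminants, the Euler product can replace the kernels. The case $\theta=1$ of the following argument is a second proof of the discriminant bound in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:halfplane}]
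If the theorem fails, there is a sequence of fields $K$, with $n\to\infty$ and no zeros in $\sigma>\theta$, such that $D_K\le A_\theta^{r_1}B_\theta^{2r_2}e^{o(n)}$. Their root discriminants are bounded. Pass to a subsequence along which $r_1/n$ converges and $\frac1{2n}\ln D_K\to\lambda\ge0$. Define $g$, $h_\theta$, and $\varphi_\theta$ using the limiting proportions of places. Lemma~\ref{lem:potential}(a) gives
\begin{equation}\label{eq:assumption}
 \lambda+\varphi_\theta'(\theta)\le0.
\end{equation}

\emph{The limit of the Euler products.} The functions $\frac1n\log((s-1)\zeta_K(s))$ are holomorphic on $\sigma>\theta$ and bounded at $s=2$. By \eqref{eq:Xi} and the Euler product, their real parts are locally uniformly bounded above. After passing to a subsequence, they converge locally uniformly to a holomorphic function $z$.

The Dirichlet coefficients of $\frac1n\log\zeta_K$ lie in $[0,1]$. Thus $z$ is given for $\sigma>1$ by a Dirichlet series with nonnegative coefficients. By Landau's theorem, this series converges for $\sigma>\theta$. In that half-plane,
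\[
 \Re z(s)\le z(\sigma),\qquad z(\sigma)\ge0,\qquad z'(\sigma)\le0.
\]

\emph{A subharmonic comparison.} Let $\mathcal V$ be the upper semicontinuous envelope of $\limsup\frac1n\ln|\Xi_K|$. By \eqref{eq:Xi}, it is subharmonic and bounded above on $-1<\sigma<2$; see~\cite[\S3.4]{Ransford}. It is symmetric about $\sigma=\frac12$, and equals $\lambda\sigma+\Re g+\Re z$ for $\sigma>\theta$. For $\theta<\theta'<\frac32$, put
\[
 \mathcal W=\mathcal V-\Re h_{\theta'}-\lambda\theta'-z(\theta').
\]
This function is subharmonic, has upper bound $O(1+|t|)$, and is nonpositive on the lines $\sigma=\theta'$ and $\sigma=1-\theta'$. By Phragm\'en--Lindel\"of, it is nonpositive between them. Moreover,
\begin{equation}\label{eq:slope}
 \mathcal W(\theta')=0,\qquad
 \partial_\sigma\mathcal W(\theta')\le\lambda+\varphi_{\theta'}'(\theta').
\end{equation}

\emph{The gain.} Since $\theta>\frac56$, we can fix $\sigma_0$ with $\frac12<\sigma_0<\theta-\frac13$. Theorem~\ref{thm:weyl} and Lemma~\ref{lem:potential}(b) give, for $|t|>64$ and uniformly in $\theta'$,
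\[
 \mathcal W(\sigma_0+\ii t)\le\Bigl(\frac16-\frac{\theta-\sigma_0}2\Bigr)\ln|t|+O(1).
\]
The coefficient is negative. Hence $\mathcal W(\sigma_0+\ii t)\le-1$ for $|t|\ge T_0$, where $T_0$ does not depend on $\theta'$.

In the strip $\sigma_0<\sigma<\theta'$, whose width $\ell$ lies in $[\frac13,1]$, the function $-\mathcal W$ therefore dominates the harmonic measure of these two boundary rays. Differentiating the Poisson kernel of the strip at $\theta'$ gives
\[
 \partial_\sigma\mathcal W(\theta')
 \ge\frac\pi{4\ell^2}\int_{|t|\ge T_0}\sech^2\frac{\pi t}{2\ell}\,dt
 \ge1-\tanh\frac{3\pi T_0}2>0.
\]
Combining this with \eqref{eq:slope} and letting $\theta'\downarrow\theta$ contradicts \eqref{eq:assumption}.
\end{proof}

\end{document}
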